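\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,enumerate}

\def\s{\mathbb{S}}
\def\h{\mathbb{H}}
\def\r{\mathbb{R}}
\def\c{\mathbb{C}}
\def\p{\mathbb{P}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\arcsinh}{arcsinh}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Area}{Area}

\begin{document}

\title{Maximal Laplace eigenvalues of compact surfaces of large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the $k$-th Laplace eigenvalue of any metric on a compact surface, orientable or not, by the first radial Neumann eigenvalue of a geodesic disc of constant curvature. This determines the growth of the supremum of $\lambda_k\cdot\Area$: it is asymptotic to $\pi|\chi|/2$ when $k=o(|\chi|)$. In particular the optimal constant in the Yang--Yau inequality is $(1+o(1))\pi g$ in genus $g$. We also prove that almost extremal metrics are asymptotically hyperbolic. As an application, the minimal surfaces in spheres which maximize the first eigenvalue converge, at almost all their points, to the hyperbolic plane of curvature $-8$.
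\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a compact connected surface without boundary, with Euler characteristic $\chi$. Each Riemannian metric on $\Sigma$ has Laplace eigenvalues $0=\lambda_0<\lambda_1\leq\lambda_2\leq\cdots$. Their product with the area does not change under scaling, and one defines
\[
\Lambda_k(\Sigma)=\sup\,\lambda_k\cdot\Area(\Sigma),
\]
the supremum being taken over all metrics. We write $\Lambda_k(g)$ when $\Sigma$ is orientable of genus $g$.

Hersch \cite{He} found that $\Lambda_1=8\pi$ for the sphere, Li and Yau \cite{LY} that $\Lambda_1=12\pi$ for the projective plane, and Nadirashvili \cite{N} that $\Lambda_1=8\pi^2/\sqrt3$ for the torus. For arbitrary genus, the inequality of Yang and Yau \cite{YY}, in the form given in \cite{EI}, is $\Lambda_1(g)\leq 8\pi[(g+3)/2]$. Karpukhin \cite{K} obtained a bound of order $8\pi|\chi|$ for non-orientable surfaces. Higher eigenvalues were treated by Korevaar \cite{Ko}, Grigor'yan, Netrusov and Yau \cite{GNY} and Hassannezhad \cite{Ha}, with constants which are not sharp.

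Buser, Burger and Dodziuk \cite{BBD} showed that linear growth in $g$ does occur, which leaves the problem of finding the rate. For hyperbolic metrics $\lambda_1\leq 1/4+o(1)$ as $g\to\infty$, by Huber \cite{Hu} and Cheng \cite{Ch}. Hide and Magee \cite{HM} proved that $1/4$ is approached along a sequence of genera, and Anantharaman and Monk \cite{AM} that it is approached in all large genera. On the other side, Karpukhin and Vinokurov \cite{KV}, extending a method of Ros \cite{R1}, lowered the coefficient $4\pi$ of Yang and Yau, and Ros \cite{R2} lowered it again. The best estimates that we know of are
\[
\pi\leq\liminf_{g\to\infty}\frac{\Lambda_1(g)}{g}\leq\limsup_{g\to\infty}\frac{\Lambda_1(g)}{g}\leq 4(3-\sqrt5)\pi\approx 3.056\,\pi .
\]

In this paper we close this gap. Our first result (Theorem \ref{thm:comparison}) is a comparison which needs no hypothesis on the curvature:
\begin{quote}
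\emph{On a compact surface of area $1$, $\lambda_k$ is at most the first positive radial Neumann eigenvalue of a geodesic disc of area $1/k$ in the simply connected surface of constant curvature $2\pi\chi$.}
\end{quote}
For $k=1$ it is sharp on the sphere and on the projective plane. It is also sharp as $\chi\to-\infty$. Indeed, Theorem \ref{thm:limit} shows that $\Lambda_k(\Sigma)/|\chi|\to\pi/2$ whenever $k/|\chi|\to0$, for orientable and non-orientable surfaces alike, and so $\Lambda_1(g)/g\to\pi$. Section 5 describes the metrics which come close to this limit. Their area measures approach the hyperbolic ones, and the hyperbolic metrics in their conformal classes have large injectivity radius at most points (Theorem \ref{thm:stability}).

Our method has points in common with the work of Torralbo and Urbano \cite{TU} on stable surfaces in the Berger spheres. There a quadratic form is evaluated on all the components of a vector valued map, chosen so that the sum can be computed. Their maps come from two sources: meromorphic functions of controlled degree, balanced as in \cite{YY}, and the first standard embedding of the complex projective plane in a Euclidean space. Our construction has ingredients of both kinds. We take a holomorphic curve of very high degree in $\c\p^{n-1}$, apply the standard embedding by Hermitian matrices to \emph{all} its osculating spaces, and add the results with weights. The Pl\"ucker formulas give the energy. As the degree grows, they turn into the relation between the length and the area of a geodesic circle.

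The use of the curve alone is due to Bourguignon, Li and Yau \cite{BLY}, and the maps in \cite{R1,KV,R2} involve the curve and its tangent lines. Balancing in flag manifolds was studied by Biliotti and Ghigi \cite{BG}. Our way of handling several eigenfunctions at once is in the spirit of Kr\"oger \cite{Kr}, and Caniato \cite{Ca} has recently used balanced holomorphic test maps to estimate the Morse index of minimal surfaces. To descend to non-orientable surfaces without losing a constant we use Lieb's concavity theorem \cite{L}.

In the last section we apply these results to the minimal surfaces in spheres which realize $\Lambda_1$. We show that their induced metrics converge smoothly, at almost all points, to the metric of constant curvature $-8$, and that their codimension tends to infinity (Theorem \ref{thm:minimal}).

\section{Osculating flags of holomorphic curves}

Let $\tilde\Sigma$ be a compact Riemann surface of genus $\tilde g$. Let $f:\tilde\Sigma\to\c\p^{n-1}$, $n\geq2$, be a holomorphic curve of degree $d$ which is \emph{full}, i.e.\ not contained in a hyperplane. By the Riemann--Roch theorem, such curves exist for every $d>2\tilde g$, with $n=d+1-\tilde g$.

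If $Z(z)\in\c^n$ is a local holomorphic lift of $f$, the $i$-th osculating space is
\[
E_i=\mathrm{span}\{Z,Z',\dots,Z^{(i-1)}\},\qquad 1\leq i\leq n-1 .
\]
We will need the following classical facts (see \cite[Chapter 2, Section 4]{GH}).

\begin{enumerate}
\item $E_i$ has dimension $i$ away from a finite set, and it extends to a holomorphic map from $\tilde\Sigma$ to the Grassmannian of $i$-planes. At every point $E_1\subset\dots\subset E_{n-1}$.

\item The degree $d_i$ of this map satisfies
\begin{equation}\label{eq:plucker}
d_i\leq i\,d+i(i-1)(\tilde g-1).
\end{equation}
Indeed, $Z\wedge Z'\wedge\dots\wedge Z^{(i-1)}$ is a nonzero holomorphic section of $\Lambda^i\c^n\otimes L^i\otimes K^{i(i-1)/2}$, where $L=f^*\mathcal O(1)$ and $K$ is the canonical bundle.

\item For each $i$-dimensional subspace $P\subset\c^n$, the orthogonal projection $E_i(x)\to P$ is invertible for all but finitely many $x$. This is because the Wronskian of $i$ linearly independent holomorphic functions is not identically zero.
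\end{enumerate}

We regard the Hermitian $n\times n$ matrices as a Euclidean space with $\langle S,T\rangle=\tr ST$. The standard embedding of the Grassmannian sends a subspace to its orthogonal projection. Let $\Pi_i$ be the orthogonal projection onto $E_i$. Given real numbers $c_1\geq\dots\geq c_n\geq0$, we define the smooth map
\begin{equation}\label{eq:phi}
\phi=c_nI+\sum_{i=1}^{n-1}(c_i-c_{i+1})\Pi_i .
\end{equation}
At each point $\phi$ is a nonnegative matrix with eigenvalues $c_1,\dots,c_n$.

\begin{proposition}\label{prop:energy}
The Dirichlet integral of $\phi$ is
\[
\int_{\tilde\Sigma}|\nabla\phi|^2=4\pi\sum_{i=1}^{n-1}d_i\,(c_i-c_{i+1})^2 .
\]
\end{proposition}

\begin{proof}
Away from a finite set, choose a local unitary frame $\{e_1,\dots,e_n\}$ whose first $i$ vectors span $E_i$ for each $i$. Since $E_i$ is holomorphic, $\partial_z\Pi_i$ vanishes on $E_i^\perp$, and it sends a section $v$ of $E_i$ to the component of $\partial_zv$ in $E_i^\perp$. Now $\partial_z$ maps sections of $E_{i-1}$ into $E_i$, and sections of $E_i$ into $E_{i+1}$. Hence $\partial_z\Pi_i$ is a multiple of $e_{i+1}e_i^*$, and so $\langle\nabla\Pi_i,\nabla\Pi_l\rangle=0$ for $i\neq l$.

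The energy of a holomorphic curve in the Grassmannian is proportional to its degree. On a projective line the standard embedding is a round sphere of radius $1/\sqrt2$, whose energy is $4\pi$. Therefore $\int|\nabla\Pi_i|^2=4\pi d_i$, and the formula follows.
\end{proof}

\section{Balanced test functions on compact surfaces}

From now on $\Sigma$ is a compact connected surface with a conformal structure, and $\mu$ is a measure whose density is bounded and positive almost everywhere. This includes the area measure of any conformal metric, possibly with branch points. The eigenvalues $\lambda_k=\lambda_k(\mu)$ are those of the Dirichlet integral with respect to $L^2(\mu)$. If $u_0,u_1,\dots$ are corresponding orthonormal eigenfunctions, every Lipschitz function $F$ satisfies
\begin{equation}\label{eq:spectral}
\int_\Sigma|\nabla F|^2\geq\lambda_k\Bigl(\int_\Sigma F^2\,d\mu-\sum_{l=0}^{k-1}\Bigl(\int_\Sigma Fu_l\,d\mu\Bigr)^2\Bigr).
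\end{equation}
Adding over components, the same holds for maps into a Euclidean space.

If $\Sigma$ is orientable, put $\tilde\Sigma=\Sigma$ and $m=1$. Otherwise let $\tilde\Sigma$ be the orientable double cover and put $m=2$. In both cases $\tilde\Sigma$ is a Riemann surface and $2-2\tilde g=m\chi$. For a full curve $f$ and the map $\phi$ of \eqref{eq:phi}, we define on $\Sigma$
\[
\Phi(x)=\Bigl(\sum_{\tilde x}\phi(\tilde x)^2\Bigr)^{1/2},
\]
where the sum runs over the $m$ points above $x$ and we take the nonnegative square root.

\begin{proposition}\label{prop:descent}
The map $\Phi$ is Lipschitz, and
\[
|\Phi|^2=m\sum_ic_i^2,\qquad \tr\Phi\leq m\sum_ic_i,\qquad \int_\Sigma|\nabla\Phi|^2\leq\int_{\tilde\Sigma}|\nabla\phi|^2 .
\]
\end{proposition}

\begin{proof}
If $m=1$ then $\Phi=\phi$, so suppose that $m=2$. The first formula is clear. The number $\tr\Phi(x)$ is the trace norm of the $2n\times n$ matrix with blocks $\phi(\tilde x_1)$ and $\phi(\tilde x_2)$, so the second formula is the triangle inequality for that norm.

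By Lieb's theorem \cite{L}, the function $(S,T)\mapsto\tr S^{1/2}T^{1/2}$ is jointly concave on pairs of nonnegative matrices. It is homogeneous of degree one, and hence superadditive. Expanding the squares, this says that
\[
|(S_1+S_2)^{1/2}-(T_1+T_2)^{1/2}|^2\leq|S_1^{1/2}-T_1^{1/2}|^2+|S_2^{1/2}-T_2^{1/2}|^2 .
\]
So for nearby points $x,y$ with corresponding lifts,
\[
|\Phi(x)-\Phi(y)|^2\leq|\phi(\tilde x_1)-\phi(\tilde y_1)|^2+|\phi(\tilde x_2)-\phi(\tilde y_2)|^2 .
\]
This gives the Lipschitz property and the third formula.
\end{proof}

For a traceless Hermitian matrix $B$, the curve $e^Bf$ is again full of degree $d$, and its osculating spaces are $e^BE_i$. We denote by $\phi_B$ and $\Phi_B$ the maps built from it. The next result replaces the balancing argument of Hersch, Yang and Yau.

\begin{proposition}\label{prop:balance}
If $c_1>\dots>c_n\geq0$, there exists $B$ such that $\int_\Sigma\Phi_B\,d\mu$ is a multiple of the identity.
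\end{proposition}

\begin{proof}
The traceless part $\mathcal M(B)$ of $\int_\Sigma\Phi_B\,d\mu$ is a continuous vector field on the space of traceless Hermitian matrices. By Brouwer's theorem, it is enough to prove that $\langle B,\mathcal M(B)\rangle>0$ when $|B|$ is large.

Suppose instead that $|B_j|\to\infty$ and $\langle B_j,\mathcal M(B_j)\rangle\leq0$. Let $t_1^j\geq\dots\geq t_n^j$ be the eigenvalues of $B_j$. Let $P_p^j$ be the projection onto the first $p$ vectors of a corresponding orthonormal eigenbasis. Then
\begin{equation}\label{eq:B}
B_j=\sum_{p=1}^{n-1}(t_p^j-t_{p+1}^j)\Bigl(P_p^j-\frac pnI\Bigr).
\end{equation}
Passing to a subsequence, $P_p^j\to P_p$ and $(t_p^j-t_{p+1}^j)/|B_j|\to b_p\geq0$, where not all the $b_p$ vanish.

Fix $p$ with $b_p>0$. Let $x\in\Sigma$ be such that $P_p$ is injective on $E_p(\tilde x)$ for each lift $\tilde x$. By fact (3) of Section 2, this excludes only finitely many points. For large $j$, $E_p(\tilde x)$ is the graph of a linear map from the image of $P^j_p$ to its kernel, with norm bounded independently of $j$. Applying $e^{B_j}$ multiplies this norm by at most $\exp(t_{p+1}^j-t_p^j)$, which tends to zero. So $e^{B_j}E_p(\tilde x)$ converges to the image of $P_p$.

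It follows that any limit of a subsequence of $\phi_{B_j}(\tilde x)$ commutes with $P_p$, is at least $c_p$ on its image, and is at most $c_{p+1}$ on its kernel. The limits of $\Phi_{B_j}(x)$ have the same properties, with $\sqrt m\,c_p$ and $\sqrt m\,c_{p+1}$ in place of $c_p$ and $c_{p+1}$. Hence
\[
\liminf_{j\to\infty}\Bigl\langle P_p^j-\frac pnI,\Phi_{B_j}(x)\Bigr\rangle\geq\sqrt m\,\frac{p(n-p)}{n}\,(c_p-c_{p+1})>0 .
\]
The maps $\Phi_{B_j}$ are uniformly bounded. So \eqref{eq:B} and Fatou's lemma give $\liminf\langle B_j,\mathcal M(B_j)\rangle/|B_j|>0$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:discrete}
Suppose that $\tilde\Sigma$ admits a full holomorphic curve of degree $d$ in $\c\p^{n-1}$. Then for any $k\geq1$ and any $c_1\geq\dots\geq c_n\geq0$,
\begin{multline}\label{eq:discrete}
\lambda_k\,\mu(\Sigma)\Bigl(m\sum_{i=1}^nc_i^2-\frac{km^2}{n}\Bigl(\sum_{i=1}^nc_i\Bigr)^2\Bigr)\\
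\leq4\pi\sum_{i=1}^{n-1}\bigl(id+i(i-1)(\tilde g-1)\bigr)(c_i-c_{i+1})^2 .
\end{multline}
\end{proposition}

\begin{proof}
By continuity we can assume that the $c_i$ are strictly decreasing. By Proposition \ref{prop:balance} we can also assume that $\int_\Sigma\Phi\,d\mu=\tau I$. Put $\sigma=m\sum_ic_i$. Then $\tr\Phi\leq\sigma$, and so $\tau\leq\sigma\mu(\Sigma)/n$.

Let $u$ be a function with $\int u^2\,d\mu=1$, and let $T=\int u\Phi\,d\mu$. As $\Phi\geq0$, the Cauchy--Schwarz inequality gives $(\tr T\Phi)^2\leq\tr\Phi\cdot\tr T^2\Phi$. Therefore
\[
|T|^2=\int_\Sigma u\,\tr(T\Phi)\,d\mu\leq\Bigl(\sigma\int_\Sigma\tr(T^2\Phi)\,d\mu\Bigr)^{1/2}=(\sigma\tau)^{1/2}|T| ,
\]
and hence $|T|^2\leq\sigma^2\mu(\Sigma)/n$.

We use this bound for $u=u_0,\dots,u_{k-1}$ in \eqref{eq:spectral}, with $F=\Phi$. Propositions \ref{prop:energy} and \ref{prop:descent}, together with \eqref{eq:plucker}, then give \eqref{eq:discrete}.
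\end{proof}

\begin{remark}
Take $k=m=1$. If $c_1$ is the only nonzero weight, \eqref{eq:discrete} is the inequality of \cite{BLY} for curves, and for $n=2$ it is that of \cite{YY}. Two nonzero weights give test maps of the kind used in \cite{R1,KV,R2}. In the next section the number of nonzero weights tends to infinity.
\end{remark}

\section{Upper bounds for the eigenvalues}

In the simply connected surface of constant curvature $2\pi\chi$, the boundary of a geodesic disc of area $s$ has squared length $4\pi s(1-\chi s/2)$. So the first positive radial Neumann eigenvalue of the disc of area $1/k$ is
\[
\nu(\chi,k)=\inf_w\frac{4\pi\int_0^{1/k}s(1-\chi s/2)\,w'(s)^2\,ds}{\int_0^{1/k}(w-\bar w)^2\,ds}.
\]
Here $w$ runs over the nonconstant $C^1$ functions on $[0,1/k]$, and $\bar w$ is the mean value of $w$. We denote by $j_{1,1}\approx3.832$ the first positive zero of the Bessel function $J_1$.

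\begin{theorem}\label{thm:comparison}
Let $\Sigma$ be a compact connected surface, orientable or not, and let $k\geq1$. Then
\[
\Lambda_k(\Sigma)\leq\nu(\chi,k).
\]
In particular, if $\chi<0$,
\begin{equation}\label{eq:explicit}
\Lambda_k(\Sigma)\leq\frac{\pi|\chi|}{2}\left(1+\frac{j_{1,1}^2}{\arcsinh^2\sqrt{|\chi|/(2k)}}\right).
\end{equation}
\end{theorem}

\begin{proof}
Given $w$, define $c(s)=\int_s^{1/k}|w'|$ for $0\leq s\leq1/k$, and $c(s)=0$ for $s\geq1/k$. This function is nonnegative and nonincreasing. On $[0,1/k]$ we have $|c(s)-c(t)|\geq|w(s)-w(t)|$, and so
\begin{equation}\label{eq:variance}
\begin{split}
\int_0^\infty c^2\,ds-k\Bigl(\int_0^\infty c\,ds\Bigr)^2&=\frac k2\int_0^{1/k}\!\!\int_0^{1/k}(c(s)-c(t))^2\,ds\,dt\\
&\geq\int_0^{1/k}(w-\bar w)^2\,ds .
\end{split}
\end{equation}

We apply Proposition \ref{prop:discrete} with $d$ large, $n=d+1-\tilde g$ and $c_i=c(mi/n)$. Divide \eqref{eq:discrete} by $n$ and let $d\to\infty$. All the sums are Riemann sums with step $m/n$. Since $d/n\to1$ and $(\tilde g-1)/m=-\chi/2$, we get
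\[
\lambda_k\,\mu(\Sigma)\Bigl(\int_0^\infty c^2\,ds-k\Bigl(\int_0^\infty c\,ds\Bigr)^2\Bigr)\leq4\pi\int_0^{1/k}s\Bigl(1-\frac{\chi s}{2}\Bigr)c'(s)^2\,ds .
\]
As $c'^2=w'^2$, this and \eqref{eq:variance} prove the first assertion.

Suppose now that $\chi<0$. By scaling, $\nu(\chi,k)=2\pi|\chi|\,\nu_0$, where $\nu_0$ is the first positive radial Neumann eigenvalue of the disc of radius
\[
R=2\arcsinh\sqrt{|\chi|/(2k)}
\]
in the hyperbolic plane $\h^2$ of curvature $-1$.

Let $y(r)\cos\theta$ be the lowest Dirichlet eigenfunction of this form on the disc, with eigenvalue $\beta$. The radial function $w=-(y'+y\coth r)$ satisfies $w'=\beta y$. So it is a Neumann eigenfunction with eigenvalue $\beta$, and $\nu_0\leq\beta$. Substituting $v=y\sqrt{\sinh r}$, we see that $\beta$ is the first Dirichlet eigenvalue of
\[
-v''+\Bigl(\frac14+\frac{3}{4\sinh^2r}\Bigr)v
\]
on $]0,R[$. We use $\sinh r\geq r$ and test with $v=\sqrt r\,J_1(j_{1,1}r/R)$. This gives $\beta\leq1/4+j_{1,1}^2/R^2$, which is \eqref{eq:explicit}.
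\end{proof}

\begin{remark}
The functions $w=1-s$ and $w=(1-s)^2$ give $\nu(2,1)\leq8\pi$ and $\nu(1,1)\leq12\pi$, which are the sharp bounds of Hersch and of Li and Yau. For the torus, $\nu(0,1)=\pi j_{1,1}^2\approx46.12$, while the true value is $8\pi^2/\sqrt3\approx45.59$.
\end{remark}

\begin{theorem}\label{thm:limit}
Let $\Sigma_j$ be compact connected surfaces, orientable or not, with Euler characteristics $\chi_j\to-\infty$. Let $k_j\geq1$ satisfy $k_j/|\chi_j|\to0$. Then
\[
\lim_{j\to\infty}\frac{\Lambda_{k_j}(\Sigma_j)}{|\chi_j|}=\frac\pi2 .
\]
In particular $\lim_{g\to\infty}\Lambda_1(g)/g=\pi$.
\end{theorem}

\begin{proof}
The upper bound follows from \eqref{eq:explicit}. For the lower bound it is enough to consider $k_j=1$. By \cite{AM}, for each $\varepsilon>0$ and every sufficiently large $g$ there is a compact orientable hyperbolic surface of genus $g$ with $\lambda_1\geq1/4-\varepsilon$. Its area is $2\pi|\chi|$, so this settles the orientable case.

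A non-orientable surface is obtained from an orientable one by adding one or two cross-caps, which changes $\chi$ by at most $2$. Remove from the above hyperbolic surface one or two geodesic discs of small radius, and identify antipodal points on each boundary circle. The resulting metric is continuous. Its first eigenvalue is at least the first positive Neumann eigenvalue of the surface with the discs removed, and the latter tends to the original $\lambda_1$ as the radius tends to zero \cite{RT}. A uniform approximation by smooth metrics finishes the proof.
\end{proof}

\begin{remark}
The hypothesis on $k_j$ cannot be weakened, since $\Lambda_{k+1}(g)\geq\Lambda_k(g)+8\pi$ by Colbois and El Soufi \cite{CE}.
\end{remark}

\section{Almost extremal metrics}

In this section $\chi<0$ and $h$ is the hyperbolic metric in the conformal class of $\Sigma$, so that $\Sigma=\h^2/\Gamma$. Distances, balls, gradients, the injectivity radius $\inj$ and the area measure $A$ all refer to $h$. We write $|\Sigma|=A(\Sigma)=2\pi|\chi|$. The letter $C$ denotes universal constants, and $C_R$ denotes constants which depend only on $R$.

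We say that a sequence $(\Sigma_j,\mu_j)$ is \emph{almost extremal} if there are integers $k_j\geq1$ with
\[
\frac{k_j}{|\chi_j|}\to0,\qquad\lambda_{k_j}(\mu_j)\geq\frac14,\qquad\frac{\mu_j(\Sigma_j)}{|\Sigma_j|}\to1 .
\]
Any sequence of metrics which realizes the limit in Theorem \ref{thm:limit} becomes almost extremal after scaling.

\begin{theorem}\label{thm:stability}
Let $(\Sigma_j,\mu_j)$ be an almost extremal sequence. Then:
\begin{enumerate}
\item $\displaystyle\frac1{|\Sigma_j|}\sup\Bigl\{\int w\,d\mu_j-\int w\,dA\ :\ |w|\leq1,\ |\nabla w|\leq1\Bigr\}\to0$;
\item for every $r>0$, $A(\{\inj<r\})/|\Sigma_j|\to0$.
\end{enumerate}
\end{theorem}

Part (2) is analogous to the fact that Ramanujan graphs have few short cycles \cite{AGV}. For the proof we first show that $\mu$ cannot concentrate, by a local use of the method of \cite{GNY,Ha}. We need the following statement \cite[Theorem 1.1]{GNY}.

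\begin{quote}
\emph{Let $X$ be a compact metric space in which each ball can be covered by $N$ balls of half its radius, and let $\omega$ be a nonzero finite non-atomic Radon measure on $X$. For each $l\geq1$ there are $l$ annuli $\{a_i\leq d(\cdot,q_i)<b_i\}$, each of measure at least $c(N)\,\omega(X)/l$, such that the annuli $\{a_i/2\leq d(\cdot,q_i)<2b_i\}$ are pairwise disjoint.}
\end{quote}

\begin{proposition}\label{prop:truncation}
If $\lambda_k(\mu)\geq1/4$, there is a measure $\mu'\leq\mu$, with density positive almost everywhere, such that
\[
\mu(\Sigma)-\mu'(\Sigma)\leq Ck,\qquad \mu'(B(y,R))\leq C_R\quad\text{for all }y\in\Sigma,\ R>0 .
\]
\end{proposition}

\begin{proof}
Choose a maximal $1$-separated subset of $\Sigma$. The balls $B(p,1)$ centred at its points cover $\Sigma$. The Bishop--Gromov inequality has three consequences. First, any ball of radius $R$ meets at most $C_R$ of these balls. Second, the points $p$ can be divided into $C$ classes so that, within each class, the balls $B(p,2)$ are disjoint. Third, each $X=\overline{B(p,2)}$ has the above covering property with a universal $N$. Moreover $A(X\cap B(q,t))\leq Ct^2$ for all $q\in X$ and $t>0$.

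Call $p$ \emph{heavy} if $\mu(B(p,1))\geq C_0$, where $C_0$ will be fixed below, and put $l_p=[\mu(B(p,1))/C_0]$. For a heavy $p$ we apply the above statement with $l=l_p$ and with $\omega$ the restriction of $\mu$ to $B(p,1)$.

For each annulus, take the function of $d(\cdot,q_i)$ which equals $1$ on it, vanishes outside the enlarged annulus, and is linear in between. Multiply it by a $1$-Lipschitz cutoff which equals $1$ on $B(p,1)$ and $0$ outside $B(p,2)$. We obtain $l_p$ functions $F$, which are nonzero on pairwise disjoint subsets of $B(p,2)$ and satisfy
\[
\int|\nabla F|^2\leq C,\qquad\int F^2\,d\mu\geq c(N)\,C_0 .
\]
Fix a universal $C_0$ so large that their Rayleigh quotients are less than $1/4$.

Since $\lambda_k\geq1/4$, the sum of the $l_p$ over the heavy points of one class is at most $k$. As $\mu(B(p,1))\leq2C_0l_p$ for heavy $p$, the union $U$ of the heavy balls $B(p,1)$ has $\mu(U)\leq Ck$. We take $\mu'=\mu$ outside $U$ and $\mu'=\mu/(1+\mu(\Sigma))$ on $U$.
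\end{proof}

Now we use a test map with values in $L^2(\Sigma,A)$. For $R\geq10$ let
\[
c(t)=a\,e^{-t/2}\sin(\pi t/R)\quad\text{for }0\leq t\leq R,\qquad c(t)=0\quad\text{for }t\geq R .
\]
The constant $a>0$ is chosen so that the radial function $c$ has norm one in $L^2(\h^2)$. A direct computation gives $\pi a^2(R/2+O(1))=1$ and
\[
\int_{\h^2}|\nabla c|^2\,dA\leq\frac14+\frac CR .
\]
For $x,y\in\Sigma$ with lifts $\tilde x,\tilde y\in\h^2$ we define
\[
f_y(x)=\Bigl(\sum_{\gamma\in\Gamma}c\bigl(d(\tilde x,\gamma\tilde y)\bigr)^2\Bigr)^{1/2},\qquad
\mathcal E_R(x)=\int_\Sigma|\nabla f_y(x)|^2\,dA(y).
\]
Each $f_y$ is Lipschitz and vanishes outside $B(y,R)$. Unfolding the sum,
\begin{equation}\label{eq:unit}
\int_\Sigma f_y(x)^2\,dA(y)=1\qquad\text{for all }x\in\Sigma .
\end{equation}

\begin{proposition}\label{prop:deficit}
We have $\mathcal E_R\leq1/4+C/R$ on $\Sigma$. Moreover, for each $r>0$ there are $\delta>0$ and $R_0$, depending only on $r$, such that
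\[
\mathcal E_R(x)\leq\frac14+\frac CR-\delta\qquad\text{whenever }\inj(x)<r\text{ and }R\geq R_0 .
\]
\end{proposition}

\begin{proof}
For $z\in\h^2$ put $c_z=c(d(\tilde x,z))$. All gradients are taken in the variable $\tilde x$. Let $V(z)=\nabla\log f_y(x)$, where $y$ is the projection of $z$. This vector is defined for almost every $z$ with $c_z>0$, and it is invariant under the action of $\Gamma$ on $z$. Summing over the lifts of $y$, we have $\sum c_z\nabla c_z=f_y\nabla f_y$, and hence
\[
|\nabla f_y|^2=\sum|\nabla c_z|^2-\sum c_z^2\,|\nabla\log c_z-V(z)|^2 .
\]
Integration in $y$ gives
\[
\mathcal E_R(x)=\int_{\h^2}|\nabla c|^2\,dA-D,\qquad D=\int_{\{c_z>0\}}c_z^2\,|\nabla\log c_z-V(z)|^2\,dA(z).
\]
This proves the first assertion.

Suppose that $\inj(x)<r$. Some nontrivial element of $\Gamma$ moves $\tilde x$ less than $2r$. Its powers have unbounded displacement, so one of them, $\gamma$, satisfies
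\[
1\leq d(\tilde x,\gamma\tilde x)\leq1+2r .
\]
Place $\tilde x$ at the centre of the disc model. The isometries satisfying these inequalities form a compact set $\mathcal K$, and each of them acts nontrivially on the circle at infinity $\s^1$. So $\int_{\s^1}|\xi-\gamma\xi|^2\,d\xi$ has a positive lower bound on $\mathcal K$.

Consider the shell $S=\{z: R/3\leq d(\tilde x,z)\leq2R/3\}$, with $R$ large in terms of $r$. Comparing the integrand of $D$ at $z$ and at $\gamma z$, and using $V(\gamma z)=V(z)$, we get
\[
D\geq\frac14\int_S\min(c_z,c_{\gamma z})^2\,|\nabla\log c_z-\nabla\log c_{\gamma z}|^2\,dA(z).
\]
Let $\xi(z)\in\s^1$ be the direction from $\tilde x$ to $z$. For $z\in S$, the ratio $c_{\gamma z}/c_z$ is bounded below by a positive constant depending only on $r$. Also, as $R\to\infty$,
\[
\nabla\log c_z=\tfrac12\,\xi(z)+o(1),\qquad\nabla\log c_{\gamma z}=\tfrac12\,\gamma\xi(z)+o(1),
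\]
uniformly in $z\in S$ and $\gamma\in\mathcal K$. Finally, the measure $c_z^2\,dA(z)$ on $S$ is rotationally invariant, and its mass is at least $1/2$ for large $R$. Therefore $D\geq\delta$ for some $\delta>0$ depending only on $r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stability}]
We omit the index $j$. Let $\mu'$ be given by Proposition \ref{prop:truncation}. Then $\lambda_k(\mu')\geq1/4$ and $\mu'(\Sigma)/|\Sigma|\to1$.

Let $W$ be a Lipschitz function on $\Sigma$. We apply \eqref{eq:spectral}, for the measure $\mu'$, to $F=Wf_y$, and we integrate in $y$. By \eqref{eq:unit}, the mixed term in $|\nabla(Wf_y)|^2$ integrates to zero. For each normalized eigenfunction $u$ of $\mu'$,
\[
\begin{split}
\int_\Sigma\Bigl(\int_\Sigma Wf_yu\,d\mu'\Bigr)^2dA(y)&\leq\int_\Sigma\mu'(B(y,R))\int_\Sigma W^2f_y^2u^2\,d\mu'\,dA(y)\\
&\leq C_R\sup W^2 .
\end{split}
\]
So we obtain
\begin{equation}\label{eq:key}
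\frac14\int_\Sigma W^2\,d\mu'\leq\int_\Sigma\bigl(|\nabla W|^2+\mathcal E_RW^2\bigr)\,dA+C_R\,k\sup W^2 .
\end{equation}

First take $W=1$. For $R\geq R_0$, Proposition \ref{prop:deficit} gives
\[
\delta\,A(\{\inj<r\})\leq\frac{|\Sigma|-\mu'(\Sigma)}{4}+\frac CR|\Sigma|+C_R\,k .
\]
Divide by $|\Sigma|$, let $j\to\infty$, and then let $R\to\infty$. This proves (2).

Next take $W=1+tw$, with $0<t\leq1$, $|w|\leq1$ and $|\nabla w|\leq1$. Since $1+2tw\leq W^2\leq1+2tw+t^2$ and $W^2\leq4$, \eqref{eq:key} yields
\[
\frac t2\Bigl(\int w\,d\mu'-\int w\,dA\Bigr)\leq\frac{|\Sigma|-\mu'(\Sigma)}{4}+\Bigl(\frac54t^2+\frac CR\Bigr)|\Sigma|+C_R\,k .
\]
The right hand side does not depend on $w$. Divide by $t|\Sigma|$, and let successively $j\to\infty$, $R\to\infty$ and $t\to0$. As $\mu-\mu'$ has mass at most $Ck$, this proves (1).
\end{proof}

\begin{remark}
Inequality \eqref{eq:key} with $W=1$ holds for any $\mu$ with $\lambda_k(\mu)\geq1/4$. So it gives a second proof of the upper bound in Theorem \ref{thm:limit}, although not the explicit estimates of Theorem \ref{thm:comparison}.
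\end{remark}

\section{The maximizing minimal surfaces}

By the work of Petrides \cite{P} and of Karpukhin, Petrides and Stern \cite{KPS}, $\Lambda_1(\Sigma)$ is attained on every compact surface. The maximizing metric is induced by a branched minimal immersion $F:\Sigma\to\s^N$ into a unit sphere, whose coordinates are first eigenfunctions. Thus $\lambda_1=2$ and the area is $\Lambda_1(\Sigma)/2$. We call such an immersion \emph{maximizing}.

Song \cite{So} used random unitary representations to construct minimal surfaces in spheres of large dimension which are asymptotically hyperbolic. The following result shows that the maximizing surfaces always behave in this way.

\begin{theorem}\label{thm:minimal}
Let $F_j:\Sigma_j\to\s^{N_j}$ be maximizing immersions with $\chi_j\to-\infty$. Then their areas are $(1+o(1))\pi|\chi_j|/4$, and there are subsets $G_j\subset\Sigma_j$ with $A(G_j)/|\Sigma_j|\to1$ which have the following property.

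For any points $y_j\in G_j$ we have $\inj(y_j)\to\infty$, and the induced metrics, lifted to $\h^2$ by covering maps which send a fixed point to $y_j$, converge smoothly on compact sets to the metric $h/8$ of constant curvature $-8$.

Moreover $N_j\to\infty$. In particular the multiplicity of $\lambda_1$ for the maximizing metrics tends to infinity.
\end{theorem}

\begin{proof}
The assertion on the areas is Theorem \ref{thm:limit}. Write the induced metric as $\rho_jh$, where $\rho_j=|\nabla F_j|^2/2$. Then the measures $\mu_j=8\rho_j\,dA$ form an almost extremal sequence with $k_j=1$. We use the same letters for lifts to $\h^2$.

We first choose $G_j$. Let $\theta_l$, $l\geq1$, be smooth nonnegative radial functions on $\h^2$ with integral one and support in the disc of radius $1/l$. The functions
\[
H_{j,l}(y)=\int_{\h^2}\theta_l(d(y,z))\,d\mu_j(z)-1
\]
descend to $\Sigma_j$. Put $w(x)=\int_{\h^2}\theta_l(d(x,z))\sgn H_{j,l}(z)\,dA(z)$. By the symmetry of the kernel,
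\[
\int_{\Sigma_j}|H_{j,l}|\,dA=\int_{\Sigma_j}w\,d\mu_j-\int_{\Sigma_j}w\,dA .
\]
Here $|w|\leq1$, and $|\nabla w|$ is bounded in terms of $l$. By Theorem \ref{thm:stability}(1), the mean value of $|H_{j,l}|$ on $\Sigma_j$ tends to zero for each $l$. Therefore, for each integer $q\geq1$, the same holds for the mean value of
\[
Y_{j,q}(y)=\sum_{l\leq q}\int_{B(\tilde y,q)}|H_{j,l}|\,dA ,
\]
where the ball is taken in $\h^2$. Using also Theorem \ref{thm:stability}(2), we can choose $q_j\to\infty$ so slowly that the sets
\[
G_j=\{y\in\Sigma_j:\ Y_{j,q_j}(y)\leq1/q_j,\ \inj(y)\geq q_j\}
\]
satisfy $A(G_j)/|\Sigma_j|\to1$.

Now take $y_j\in G_j$ and centre the covering maps at these points. For each $l$, $H_{j,l}\to0$ in $L^1_{\mathrm{loc}}(\h^2)$. So the measures $\mu_j$ are locally uniformly bounded, and the convolution of any weak limit with each $\theta_l$ equals $1$. Hence $\rho_j\,dA\to dA/8$ weakly.

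By the Gauss equation, the induced metric has curvature at most $1$. This means that $\Delta\log\rho_j\geq-2-2\rho_j$ where $\rho_j>0$, and so on all of $\h^2$
\[
\Delta\rho_j\geq-2\rho_j-2\rho_j^2 .
\]
For nonnegative solutions of this inequality there is a universal $\varepsilon>0$ such that, for $t\leq1$, $\int_{B(x,t)}\rho_j\,dA\leq\varepsilon$ implies $\rho_j\leq C/t^2$ on $B(x,t/2)$ (see the proof of Theorem 2.2 in \cite{Sc}). By the weak convergence, the hypothesis holds for a fixed small $t$ and all large $j$, uniformly for $x$ in a compact set. Thus the $\rho_j$ are locally uniformly bounded.

The immersions satisfy $\Delta F_j=-2\rho_jF_j$. We apply interior elliptic estimates to the functions $\langle F_j,v\rangle$ and take the supremum over unit vectors $v$. This bounds $F_j$ locally in $C^{1,\alpha}$, with constants independent of $N_j$. Then $\rho_j$ is locally bounded in $C^{0,\alpha}$, and by iteration all the derivatives of $F_j$ and $\rho_j$ are locally bounded. It follows that $\rho_j\to1/8$ smoothly on compact sets.

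Finally, suppose that $N_j$ is bounded along a subsequence. Then a further subsequence of the $F_j$ converges to a minimal immersion of $\h^2$ into a finite dimensional sphere, with constant curvature $-8$. Bryant \cite{Br} proved that a minimal surface in such a sphere cannot have constant negative curvature. So $N_j\to\infty$. Applying this to the smallest great sphere containing $F_j(\Sigma_j)$ gives the assertion on the multiplicity.
\end{proof}

On $G_j$ the density $\rho_j$ tends uniformly to $1/8$, so these sets also carry almost all of the induced area. Consequently the Gauss curvature of the maximizing minimal surfaces tends to $-8$ outside a set whose share of their area tends to zero.

\end{document}
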